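# The arithmetic fundamental lemma for spherical Hecke algebras of orthogonal groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** For $p\ge5$ we compute the arithmetic intersection numbers of Hecke translates of diagonal cycles on GSpin Rapoport–Zink spaces, in every dimension and for every regular semisimple element. They are central derivatives of metaplectic orbital integrals. We also prove the corresponding fundamental lemma for the spherical Hecke algebra. Both identities follow from a rigidity theorem, which characterizes spherical orbital integrals by two symmetries.

## 1. Introduction

### 1.1. Motivation

The arithmetic Gan–Gross–Prasad conjecture [GGP, §27] relates the diagonal cycle on a product of two orthogonal or unitary Shimura varieties to a central derivative $L'(1/2,\pi)$. To separate the representations $\pi$, one intersects this cycle with its Hecke translates. At a prime of good reduction this leads to intersection numbers on Rapoport–Zink spaces.

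In the unitary case, the arithmetic fundamental lemma (AFL) of W. Zhang [Z12] expresses these numbers as derivatives of orbital integrals. It is now a theorem [Z21, MZ], and it concerns the unit of the Hecke algebra. Li–Rapoport–Zhang [LRZ] conjectured an extension to the spherical Hecke algebra and proved it for $\mathrm U(1)\times\mathrm U(2)$. For unitary groups one can avoid this extension by placing Hecke operators at split primes. Orthogonal groups have no such primes.

In the orthogonal case, Li–Zhu [LZu] computed the intersection number for the unit function and a *minuscule* element, and He–Li–Zhu [HLZ] removed their lower bound on $p$. No analytic side was available then, beyond the rank one work of Krishna [Kr]. Recently Mao–Wan [MW] unfolded a relative trace formula for $\mathrm{SO}(2m+1)\times\mathrm{SO}(2m)$. They proved its fundamental lemma for the unit function when the residue field has more than three elements, and left open the case of the Hecke algebra.

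In this article we formulate and prove the AFL for orthogonal groups, for all regular semisimple elements and for the whole spherical Hecke algebra.

### 1.2. The main results

Fix $p\ge5$ and $n\ge3$, and put $m=\lfloor n/2\rfloor$. Let $V$ be an $n$-dimensional quadratic space over $\mathbb Q_p$ that contains a self-dual lattice, with $q(x)=\langle x,x\rangle$. Let $\mathbb V$ be the space with the same dimension and determinant and the opposite Hasse invariant.

Let $\mathcal H$ be the spherical Hecke algebra of $\mathrm O(V)$. We view its elements as invariant functions $f(L,L')$ of two self-dual lattices. It has a basis $1_\lambda$ indexed by the relative positions $\lambda_1\ge\dots\ge\lambda_\rho\ge0$, where $\rho\in\{m,m-1\}$ is the Witt index. Let $\mathcal H'$ be the spherical Hecke algebra of $\mathrm{GL}_{2m}(\mathbb Q_p)$. Functoriality gives a surjection
$$\mathrm{res}:\mathcal H'\to\mathcal H .$$
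It evaluates Satake transforms at $(z_1^{\pm1},\dots,z_m^{\pm1})$ if $\rho=m$, and at $(z_1^{\pm1},\dots,z_{m-1}^{\pm1},1,-1)$ otherwise.

A pair $(g,x)$ consisting of an isometry and a vector is *regular semisimple* if $x,gx,\dots,g^{n-1}x$ is a basis. For such a pair in $V$ put
$$\mathrm{Lat}(g,x,f)=\sum_{L\ni x}f(L,gL),$$
where $L$ runs over self-dual lattices.

Let $\mathcal N=p^{\mathbb Z}\backslash\mathrm{RZ}$ be the GSpin Rapoport–Zink space, with special divisors $\mathcal Z(x)$ and Hecke correspondences $\mathcal T_\lambda$ (§2). For a regular semisimple pair in $\mathbb V$ put
$$\mathrm{Int}(g,x,1_\lambda)=\chi\big(\mathcal N\times\mathcal N,\ \mathcal O_{\mathcal T_\lambda}\otimes^{\mathbb L}\mathcal O_{(1,g)\mathcal Z(x)}\big),$$
and extend linearly to $\mathcal H$. If $q(x)=1$, then $\mathcal Z(x)$ is the Rapoport–Zink space $\mathcal N^\flat$ of $x^\perp$, and $\mathrm{Int}(g,x,f)=\langle T_f\Delta,g\Delta\rangle$ for the diagonal cycle $\Delta\subset\mathcal N^\flat\times\mathcal N$. For the unit function this is the number studied in [LZu].

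To a regular semisimple pair in either space and $f'\in\mathcal H'$ we attach in §5.1 an explicit finite sum $\mathrm{Orb}(g,x,f',s)$. For odd $n$ and $q(x)=1$ it has the form of the local orbital integrals of [MW], with $f'$ on the factor carrying the Shalika period and with center $s=0$.

**Theorem A.** *Let $f'\in\mathcal H'$ and $f=\mathrm{res}(f')$.*

1. (Theorem 5.4.1) *For every regular semisimple pair in $V$, we have $\mathrm{Orb}(g,x,f',0)=\mathrm{Lat}(g,x,f)$.*
2. (Theorem 5.5.1) *For every regular semisimple pair in $\mathbb V$, we have $\mathrm{Orb}(g,x,f',0)=0$ and*
$$\mathrm{Int}(g,x,f)\cdot\log p=2\,\frac{d}{ds}\Big|_{s=0}\mathrm{Orb}(g,x,f',s).$$

The factor $2$ accounts for the two components of $\mathcal N$. Since $q(x)$ is arbitrary, the theorem also computes the intersection numbers for Hecke operators on the smaller factor $\mathcal N^\flat$ (Corollary 5.5.2). We do not treat non-trivial Hecke operators on both factors at the same prime, or $p=3$. The global conjecture is not proved here.

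The main tool is the following statement, which involves no geometry.

**Theorem B** (Theorem 4.1.2). *Let $D(g,x)$ be a conjugation invariant function on the pairs in $V$ or in $\mathbb V$. Suppose that, in the sense of Definition 4.1.1,*

- *$D(g,\cdot)$ is fixed by $\mathrm{SL}_2(\mathbb Z_p)$ in the Weil representation;*
- *$D(gr_x,x)=D(g,x)$ when $q(x)$ is a unit, where $r_x$ is the reflection in $x$;*
- *$\langle gx,x\rangle$ is bounded on the support of $D$.*

*In the case of $V$, we have $D=\mathrm{Lat}(\cdot,\cdot,f)$ for a unique $f\in\mathcal H$. In the case of $\mathbb V$, we have $D=0$.*

### 1.3. Novelty of the method

The use of the Weil representation and of an uncertainty principle comes from Beuzart-Plessis [BP] and W. Zhang [Z21]. These papers, and [MW], argue by induction on the dimension, splitting off a vector of unit norm. That step respects the unit function, but it does not carry a general spherical Hecke function to a spherical one.

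We replace it by the symmetry $g\mapsto gr_x$. On the geometric side this symmetry is immediate for every Hecke operator, because $r_x$ acts trivially on $\mathcal Z(x)$. The induction then takes place inside Theorem B, for abstract functions. As a result we need no description of the special fibers of the Hecke correspondences.

### 1.4. Strategy of the proofs

When $q(x)$ is a unit, a pair $(g,x)$ is described by $q(x)$ and the characteristic polynomials $P,Q$ of $g$ and $gr_x$. The first symmetry in Theorem B lets us move $Q$ while $P$ is fixed, and the second exchanges $P$ and $Q$. Together they allow a Euclidean algorithm inside the support of $D$. It ends either at a self-dual lattice or at a space of smaller dimension.

For Theorem A(1), we show that $\mathrm{Orb}(\cdot,\cdot,f',0)$ has the two symmetries, and we identify the resulting $f$ by letting $x$ tend to $0$. For Theorem A(2), we apply Theorem B to the difference of the two sides. Its invariance under $\mathrm{SL}_2(\mathbb Z_p)$ is checked curve by curve on a derived fixed locus. For vertical curves it is a theorem of Li–Zhang [LZa]. For horizontal curves we extract it from global modularity, adapting arguments of [BKY] and [Z21].

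### 1.5. Organization of the paper

Section 2 collects background. Section 3 proves the symmetries of the intersection numbers. Section 4 proves Theorem B and is independent of §3. Section 5 defines the orbital integrals and proves Theorem A.

## 2. GSpin Rapoport–Zink spaces and Weil representations

Put $W=W(\overline{\mathbb F}_p)$. Let $C$ be an algebraic closure of $W[1/p]$, with $\mathrm{val}(p)=1$. Fix an unramified additive character $\psi$ of $\mathbb Q_p$.

### 2.1. The space $\mathcal N$

We refer to [HP, Kim, LZa]. The formal scheme $\mathcal N$ is formally smooth over $W$ of relative dimension $n-2$. Its reduced scheme is a locally finite union of projective varieties indexed by vertex lattices in $\mathbb V$. The tautological line bundle is ample on each of them.

The action of $\mathrm{SO}(\mathbb V)$ on $\mathcal N$ extends to $\mathrm O(\mathbb V)$. For odd $n$, let $-1$ act trivially. For even $n$, use a reflection that preserves the local Shimura datum. We need three facts.

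**(G1)** For $x\neq0$, the locus $\mathcal Z(x)$ where $x$ lifts to an endomorphism is a Cartier divisor, possibly empty. It is formally smooth if $q(x)$ is a unit. If $\mathcal Z(x)$ meets $\mathcal Z(y)$, then $\langle x,y\rangle\in\mathbb Z_p$. For a basis $x_1,\dots,x_n$, the intersection of the $\mathcal Z(x_i)$ is a proper scheme over some $W/p^j$.

**(G2)** [LZa, §7] For a projective curve $Z\subset\mathcal N^{\rm red}$, the function $x\mapsto\chi(\mathcal O_Z\otimes^{\mathbb L}\mathcal O_{\mathcal Z(x)})$ extends to a Schwartz function on $\mathbb V$. It is supported where $q(x)\in\mathbb Z_p$, and it is an eigenfunction of the Fourier transform.

**(G3)** The period map is étale and sends $z\in\mathcal N(\mathcal O_C)$ to a weakly admissible isotropic line $\ell\subset\mathbb V_C$. The associated Galois representation is a quadratic space $V_\ell\cong V$ containing $\mathbb V\cap\ell^\perp$. The Tate module gives a bijection $z\mapsto L_z$ from the fiber over $\ell$ to the set of self-dual lattices in $V_\ell$. We have $z\in\mathcal Z(x)$ exactly when $x\perp\ell$ and $x\in L_z$. All of this is $\mathrm O(\mathbb V)$-equivariant.

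By (G1) and (G3), the reflection $r_x$ acts trivially on $\mathcal Z(x)$ when $q(x)$ is a unit.

### 2.2. Hecke correspondences

Consider the locus in $\mathrm{RZ}\times\mathrm{RZ}$ where the quasi-isogeny between the two $p$-divisible groups and its inverse have denominator at most a given power of $p$. It is closed, and proper over each factor. Its generic fiber is a finite disjoint union of Hecke correspondences.

We let $\mathcal T_\lambda\subset\mathcal N\times\mathcal N$ be the flat closure, in the image of such a locus, of the pairs $(z,z')$ with the same period for which $(L_z,L_{z'})$ has relative position $\lambda$. It has pure dimension $n-1$. There is an integer $j=j(\lambda)$ such that, on $\mathcal T_\lambda$, if $y$ lifts at $z'$ then $p^jy$ lifts at $z$.

### 2.3. The Weil representation

Let $U$ be any quadratic space over $\mathbb Q_p$. Call $g\in\mathrm O(U)$ *separable* if its characteristic polynomial is separable. In that case write
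$$F_g=\mathbb Q_p[g+g^{-1}]=\prod F_i,\qquad U=\bigoplus U_i .$$
At most two of the $U_i$ are lines, and their sum is $U^0=\ker(g^2-1)$. Every other $U_i$ is a hermitian line over a quadratic étale algebra $E_i/F_i$, with quadratic character $\chi_i$. Let $T=\prod E_i^1$ be the product of the norm one groups.

Define $a(x)=(a_i(x))\in F_g$ by $\langle\beta x,x\rangle=\mathrm{tr}(\beta a(x))$ for $\beta\in F_g$. The pair $(g,x)$ is regular semisimple exactly when $a(x)$ is invertible. Then $a(x)$ determines $x$ up to the centralizer of $g$.

A *form* of $(U,g)$ is obtained by replacing some of the $U_i$ for which $E_i$ is a field by the other hermitian line. Each replacement preserves the determinant and changes the Hasse invariant. We write $(U^{(i)},g^{(i)})$ for the form with a single replacement at $i$.

The metaplectic cover of $\mathrm{SL}_2(F_g)$ acts on the Schwartz space $\mathcal S(U)$. Write $\mathbf n(\beta)$ and $\bar{\mathbf n}(\beta)$ for the upper and lower unipotent elements. The first multiplies by $\psi(\langle\beta x,x\rangle)$, and $\mathrm{diag}(u,u^{-1})$ sends $\phi(x)$ to a multiple of $\phi(ux)$. Let $K=\mathrm{SL}_2(\mathbb Z_p)$, embedded diagonally with its unique splitting. The functions in (G2) are fixed by $K$, and so is $1_L$ for a self-dual lattice $L$.

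Let $\mathcal R(g)$ be the space of functions
$$x\mapsto\int_T\phi(hx)\,dh,\qquad\phi\in\mathcal S(U),$$
on the vectors with $a(x)$ invertible. It is a quotient representation of $\mathcal S(U)$. It is a tensor product of unitarizable representations of the factors, each of finite length with infinite-dimensional constituents. Hence its matrix coefficients tend to zero at infinity, and *stabilizers of non-zero vectors are compact*.

### 2.4. Whittaker functions

The following facts are standard; see [KY]. Let $I(\chi_i,s)$ be the principal series of $\mathrm{SL}_2(F_i)$ unitarily induced from $\chi_i|\cdot|^s$. Put
$$\mathcal I(g,s)=\bigotimes I(\chi_i,s)\otimes\mathcal S(U^0).$$
The Jacquet integrals against the characters $b\mapsto\psi(\mathrm{tr}\,a_ib)$ attach to each vector a *Whittaker function* of $((a_i),x^0)$. At $s=0$ this identifies $\mathcal I(g,0)$ with $\bigoplus\mathcal R(g')$, the sum over all forms $g'$ of $g$.

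Let $F'$ be the product of the $F_i$ for which $U_i$ is hermitian, and put $\chi=\prod\chi_i$. Give $F'\times F'$ the hyperbolic form. For $\phi\in\mathcal S(F'\times F'\times U^0)$, the function
$$(a,x^0)\mapsto\int_{F'^\times}\phi(u^{-1}a,u,x^0)\chi(u)|u|^s\,d^\times u\tag{2.4.1}$$
is the Whittaker function of a Godement section of $\mathcal I(g,s)$. This section is holomorphic at $s=0$ and depends equivariantly on $\phi$.

For $\xi\in\mathcal I(g,0)$, extend $\xi$ to a section that is constant on $\prod\mathrm{SL}_2(\mathcal O_{F_i})$. This *flat extension* commutes with $K$. Let $\partial\xi$ be the derivative at $s=0$ of its Whittaker function, viewed as a function on $U$.

If $\xi$ belongs to a form with two or more replacements, then $\partial\xi=0$. If $\xi\in\mathcal R(g^{(i)})$, then
$$\partial\xi(x)\equiv-\tfrac12\,1_{|a_i(x)|\le1}\,\log|a_i(x)|\cdot\xi(x-x_i)\pmod{\mathcal R(g)}.\tag{2.4.2}$$
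Indeed, for small $a_i$ the $i$-th Whittaker function has the shape $\alpha(s)+\beta(s)\chi_i(a_i)|a_i|^s$. At $s=0$ the two terms cancel on the values taken on $U_i$, and they are equal on the other values.

## 3. The intersection problem and local modularity

### 3.1. First properties

Suppose $Z\subset\mathcal N\times\mathcal N$ is regularly embedded, and put $S=\mathcal T_\lambda\cap Z$. The class of $\mathcal O_{\mathcal T_\lambda}\otimes^{\mathbb L}\mathcal O_Z$ in $K_0'(S)$ is computed by deformation to the normal cone. It is the derived restriction of the cone $C_S\mathcal T_\lambda$ to the zero section of the normal bundle of $Z$.

**Lemma 3.1.1.** *The number $\mathrm{Int}(g,x,1_\lambda)$ is well defined and locally constant in $g$. It vanishes unless $p^{j(\lambda)}\langle gx,x\rangle\in\mathbb Z_p$. If $q(x)$ is a unit, it is unchanged by $g\mapsto gr_x$.*

*Proof.* At a point $(z,gz)$ of the intersection, if $y$ lifts at $z$, then $gy$ lifts at $gz$, and so $p^jgy$ lifts at $z$. Thus all the vectors $(p^jg)^ix$ lift at $z$. By (G1) the intersection lies in a proper scheme $S'$, which can be kept fixed as $g$ varies slightly. The vanishing also follows from (G1).

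If $g'$ is close to $g$, then $1\times g'g^{-1}$ acts trivially on the first infinitesimal neighborhood of $S'$. So the intersections for $g$ and $g'$ agree, together with their normal cones and normal bundles. This proves local constancy (compare [Mi]). Finally, $(1,gr_x)\mathcal Z(x)=(1,g)\mathcal Z(x)$. ∎

### 3.2. CM points

For $z\in\mathcal N(\mathcal O_C)$, let $\mathrm{ord}(x,z)$ be the valuation at $z$ of a local equation of $\mathcal Z(x)$.

Let $g\in\mathrm O(\mathbb V)$ be separable and let $E_i$ be a field. Each embedding $\sigma:E_i\to C$ gives an isotropic eigenline $\ell_\sigma$ of $g$. Step 2 below shows that $\ell_\sigma$ is in the image of the period map. The space $V_{\ell_\sigma}$ carries an action of $g$, contains $\mathbb V_j$ for $j\ne i$, and is not isometric to $\mathbb V$. So it is identified with $\mathbb V^{(i)}$, uniquely up to $E_i^1$.

A self-dual lattice $L\subset\mathbb V^{(i)}$ therefore gives points $z_{\sigma,L}$. Put
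$$\xi_L=\sum_{L'\in TL}1_{L'}\in\mathcal R(g^{(i)})^K,\qquad I_L(x)=\log p\,\sum_\sigma\sum_{L'\in TL}\mathrm{ord}(x,z_{\sigma,L'}).$$

**Proposition 3.2.1.** *We have $I_L-2\,\partial\xi_L\in\mathcal R(g)^K$.*

*Proof.* **Step 1: the singularities cancel.** Let $z=z_{\sigma,L'}$. For each $b>0$, the vectors with $\mathrm{ord}(x,z)\ge b$ form a lattice inside the lattice of special endomorphisms of the reduction of $z$. So $\mathrm{ord}(\cdot,z)$ has compact support and is locally constant where it is finite. It is also invariant under translation by the vectors where it is infinite. By (G3), these are the $x\in L'$ with $x_i=0$.

For small $x$, Grothendieck–Messing theory [MP, Proposition 5.16] gives
$$\mathrm{ord}(x,z)=\mathrm{val}\langle x,\omega\rangle=\tfrac12\mathrm{val}\,\sigma(a_i(x))+\text{const},$$
where $\omega$ is a suitable generator of $\ell_\sigma$. Summing over $\sigma$ and multiplying by $\log p$ gives $-\log|a_i(x)|$ plus a constant. Comparison with (2.4.2) shows that $I_L-2\partial\xi_L\in\mathcal R(g)$.

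**Step 2: a global CM cycle.** The rest of the proof allows any quadratic space in place of $\mathbb V^0$. Adding a self-dual lattice $M$ to $L$ tensors both functions with $1_M$, so we may assume $n\ge5$.

Choose a CM field $\mathsf E$, with totally real subfield $\mathsf F$, such that $\mathsf E\otimes\mathbb Q_p=\prod E_j$ as algebras with involution. Choose a rational space $\mathsf V=\mathsf V_{\mathsf E}\oplus\mathsf V^0$ of signature $(n-2,2)$ with $\mathsf V\otimes\mathbb Q_p=\mathbb V^{(i)}$. Here $\mathsf V_{\mathsf E}$ is a hermitian line and $\mathsf V^0$ is positive definite. Put $\mathsf T=\mathsf E^1$.

Let $\mathcal V$ be the incoherent space that is positive definite and has the same finite part as $\mathsf V$. For a non-split place $w$ of $\mathsf F$, let $\mathsf V^{(w)}$ be the global space that differs from $\mathcal V$ only at $w$.

Take a $\mathbb Q$-valued pure tensor $\phi^p\in\mathcal S(\mathsf V\otimes\mathbb A_f^p)$ that vanishes on $\mathsf V^0\otimes\mathbb Q_l$ for two primes $l$. Put $\xi^p(x)=\int_{\mathsf T(\mathbb A^p_f)}\phi^p(hx)\,dh$. We normalize measures so that the stabilizer of $L$ in $T$ and the quotient $\mathsf T(\mathbb Q)\backslash\mathsf T(\mathbb A_f)$ both have mass one.

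The torus $\mathsf T$ defines a CM cycle $Y$, with reflex field $\mathsf E$, on the Shimura variety of $\mathrm{GSpin}(\mathsf V)$. We take the level at $p$ to be given by $L$, and we view $Y$ over $\mathbb Q$. For each embedding $\sigma$ of $\mathsf E$ into $\mathbb C$ or $C$, the points of $Y$ over $\sigma$ form one $\mathsf T(\mathbb A_f)$-orbit. We give each such orbit total multiplicity one.

Let $w$ be the place of $\mathsf F$ induced by $\sigma$. We recall from [BKY, §2] and [AGHM] the description of these points.

- If $w$ is real, their Betti realization is $\mathsf V^{(w)}$.
- If $w\mid p$ splits, the special quasi-endomorphisms of their reductions form the space $\mathsf V^0$.
- If $w\mid p$ does not split, their reductions are supersingular, with special quasi-endomorphisms $\mathsf V^{(w)}$.

In the last case, uniformization identifies them with the points $z_{\sigma,L'}$ for the factor $w$, where $L'\in TL$.

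Intersect $Y$ with the generating series of special divisors attached to $1_L\otimes\phi^p$, equipped with Kudla's Green functions. Unfolding the sum over $Y$, we find that a non-split place $w\mid p\infty$ contributes
$$\Theta_w(\tau)=\sum_{x\in\mathsf T(\mathbb Q)\backslash(\mathsf V^{(w)}-\mathsf V^0)}I_w(x)\,\xi^p(x)\,e^{2\pi iq(x)\tau}.$$
For $w\mid p$, the function $I_w$ is $I_L$ formed with the factor $w$. For real $w$, each of the two embeddings above $w$ contributes half of the Green function. Thus
$$I_w(x)=\xi_L(x)\int_1^\infty e^{-4\pi|a(x)|_w\,u\,\mathrm{Im}\,\tau}\,\frac{du}u .$$

**Step 3: modularity.** Howard–Madapusi Pera [HM, Theorem B and its metrized form in §9] prove that the generating series with Bruinier's Green functions is modular of weight $n/2$. Its level is prime to $p$, and it takes values in the arithmetic Picard group of a model over $\mathbb Z[1/N]$, for some $N$ prime to $p$. By Ehlen–Sankaran [ES], changing to Kudla's Green functions adds a non-holomorphic modular form of the same level, with at most exponential growth at the cusps.

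By the choice of $\phi^p$, the Hodge bundle does not occur, and no divisor in the series meets $Y$ in characteristic zero. Taking arithmetic degrees, we find that
$$\sum_{w\mid p\infty}\Theta_w+\Theta'$$
is modular of level prime to $p$, for some Fourier series $\Theta'$ with coefficients in $\sum_{l\ne p}\mathbb Q\log l$.

**Step 4: the Eisenstein series.** Take the flat extension of $\xi_\infty\otimes\xi_L\otimes\xi^p$, where $\xi_\infty$ is the Gaussian. Form its Eisenstein series over $\mathsf F$ and its theta series in the variable $x^0$, and restrict to the diagonal. This gives a modular form $E(\tau,s)$ of weight $n/2$ and level prime to $p$.

We scale $E$ so that its term indexed by $(a,x^0)\in\mathsf F^\times\times\mathsf V^0$ is the product of the local Whittaker functions. Almost all factors equal $L_w(1,\chi)/L_w(1+s,\chi)$, where $\chi$ is the character of $\mathsf E/\mathsf F$. The terms with $a=0$ vanish to second order at $s=0$, because of the two primes $l$. A term with $a\ne0$ contributes to $E'(\tau,0)$ only if $a$ is represented by some $\mathsf V^{(w)}$, and then the derivative falls on the factor at $w$.

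For real $w$ these terms sum to $\frac12\Theta_w$, by the formula for the derivative of the weight one Whittaker function [KY]. For $w\mid l$ their coefficients lie in $\overline{\mathbb Q}\log l$. Subtracting $2E'(\tau,0)$ from the form in Step 3 therefore leaves a weakly holomorphic modular form of level prime to $p$, with coefficients in $\sum_l\overline{\mathbb Q}\log l$.

The numbers $\log l$ are linearly independent over $\overline{\mathbb Q}$ by Baker's theorem, and the space of such forms has a basis with algebraic coefficients. So the part involving $\log p$ is itself modular of level prime to $p$. This part is
$$\sum_{w\mid p}\ \sum_x D_w(x)\,\xi^p(x)\,e^{2\pi iq(x)\tau},\qquad D_w=I_w-2\partial\xi_L .$$

**Step 5: conclusion.** By Step 1, the last series is a sum of theta series of Schwartz functions on positive definite spaces. Its adelic form is fixed by $K$, by strong approximation. So for $k\in K$ the series formed with $kD_w-D_w$ vanishes.

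Only finitely many orbits contribute to each coefficient, and they have distinct invariants $(a,x^0)$. Shrinking the support of $\phi^p$ isolates any one of them. Hence $kD_w-D_w$ vanishes at the rational vectors, which are dense. ∎

### 3.3. Fixed points

**Proposition 3.3.1.** *For separable $g\in\mathrm O(\mathbb V)$ and $f\in\mathcal H$,*
$$\mathrm{Int}(g,\cdot,f)\log p\equiv2\sum_{E_i\text{ a field}}\partial\,\mathrm{Lat}(g^{(i)},\cdot,f)\pmod{\mathcal R(g)^K}.$$

*Proof.* Take $f=1_\lambda$, and let $\mathcal F\subset\mathcal N$ be the intersection of $\mathcal T_\lambda$ with the graph of $g$. Then $\mathrm{Int}(g,x,f)$ is the Euler characteristic of $\mathcal O_{\mathcal Z(x)}$ against the derived structure sheaf of $\mathcal F$.

The period of a point of $\mathcal F(\mathcal O_C)$ is an isotropic eigenline of $g$. It cannot belong to a split factor, because it would then lie in a rational isotropic subspace, which contradicts weak admissibility. So these points are the $z_{\sigma,L}$ with $1_\lambda(L,g^{(i)}L)=1$. The intersection is transverse there, since the period map is étale and the eigenvalues of $g$ are distinct.

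Next, the special fiber of $\mathcal F$ is a scheme. Indeed, at an $\overline{\mathbb F}_p[[u]]$-point of $\mathcal F$, the $n$-dimensional isocrystal has rank one over $\mathbb Q_p[g]$, so its slopes are constant. Its generic point is therefore supersingular. By uniformization [HP, §7], the point factors through $\mathcal N^{\rm red}$.

The vertex lattices that $g$ moves by a bounded distance are finite in number modulo $T$, since $g$ is semisimple. So for a sufficiently small discrete cocompact subgroup $\Lambda\subset T$, the quotient $\Lambda\backslash\mathcal F$ is a proper $p$-adic formal scheme with an ample line bundle. It is thus a projective $W$-scheme.

The normal cone of §3.1 has dimension $n-1$ and lies in a bundle of rank $n-2$. Hence the derived structure sheaf is a rational combination of integral subschemes of dimension at most one in $\Lambda\backslash\mathcal F$. Points contribute nothing to $\mathrm{Int}$. A vertical curve contributes the sum of the $\Lambda$-translates of a function in (G2). As $\mathrm{Int}(g,\cdot,f)$ is $T$-invariant, we may average these contributions over $T/\Lambda$, and they then lie in $\mathcal R(g)^K$.

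The horizontal curves contribute $\sum_i\sum_{L\bmod T}f(L,g^{(i)}L)\,I_L/\log p$. Since $\sum_{L\bmod T}f(L,g^{(i)}L)\,\xi_L=\mathrm{Lat}(g^{(i)},\cdot,f)$, Proposition 3.2.1 finishes the proof. ∎

## 4. The rigidity of spherical orbital integrals

In this section $U$ is a quadratic space of any dimension $n$ whose determinant has even valuation, and $\rho$ is its Witt index.

### 4.1. The statement

**Definition 4.1.1.** For an integer $r\ge0$, let $\mathcal D_r(U)$ be the space of $\mathrm O(U)$-invariant functions $D$ on the regular semisimple pairs with $g$ separable, such that:

- **(M)** $D(g,\cdot)\in\mathcal R(g)^K$ for every $g$.
- **(R)** $D(gr_x,x)=D(g,x)$ if $q(x)$ is a unit and $gr_x$ is separable.
- **(B)** $p^r\langle gx,x\rangle\in\mathbb Z_p$ if $D(g,x)\ne0$.

For $U=0$ this space is $\mathbb C$.

**Theorem 4.1.2.** *If $U$ has no self-dual lattice, then $\mathcal D_r(U)=0$. Otherwise the functions $\mathrm{Lat}(\cdot,\cdot,1_\lambda)$ with $\lambda_1\le r$ form a basis of $\mathcal D_r(U)$.*

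These functions clearly lie in $\mathcal D_r(U)$. To see that they are independent, take a separable $g$ in a maximally split maximal torus, with split coordinates $z_1,\dots,z_\rho$. The Iwasawa decomposition gives
$$\lim_{j\to\infty}(2j)^{-\rho}\,\mathrm{Lat}(g,p^jx,f)=\int_Nf(u^{-1}gu)\,du=|\mathrm{disc}(g)|^{-1/2}\,\hat f_{\mathrm{val}(z)}.\tag{4.1.3}$$
Here $N$ is a maximal unipotent subgroup, $\mathrm{disc}$ is the Weyl discriminant, and $\hat f_\mu$ is the coefficient of the monomial with exponent $\mu$ in the Satake transform.

It remains to bound $\dim\mathcal D_r(U)$ by $0$ and by $\binom{\rho+r}{r}$ in the two cases.

### 4.2. Enlarging the stabilizer

**Lemma 4.2.1.** *Let $0\ne\xi\in\mathcal R(g)^K$ and $t\in F_g$. Suppose $\langle tx,x\rangle\in\mathbb Z_p$ on the support of $\xi$. Then $R=\mathbb Z_p[t]$ is finite over $\mathbb Z_p$, and $\xi$ is fixed by $\mathbf n(R)$ and $\bar{\mathbf n}(R)$. In particular $\langle Rx,x\rangle\subset\mathbb Z_p$ on the support.*

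*Proof.* Let $\Gamma$ be the closed subgroup of $\mathrm{SL}_2(F_g)$ generated by $K$ and $\mathbf n(t)$. It fixes $\xi$ up to sign, so it is compact. Thus $2+t=\mathrm{tr}(\mathbf n(t)\bar{\mathbf n}(1))$ is integral. It suffices to prove $\Gamma=\mathrm{SL}_2(R)$, because a pro-$p$ group has no sign character.

Let $J$ be the radical of $R$, and write $R/J=\prod k_j$. By Dickson's theorem [Go, Theorem 2.8.4] and $p\ge5$, the group $\Gamma$ maps onto each $\mathrm{SL}_2(k_j)$. An isomorphism $\mathrm{PSL}_2(k_j)\to\mathrm{PSL}_2(k_{j'})$ matching the generators would come from a field isomorphism matching the images of $t$, which forces $j=j'$. By Goursat's lemma and perfectness, $\Gamma$ maps onto $\mathrm{SL}_2(R/J)$.

Choose a root of unity $\zeta\in\mathbb Z_p^\times$ with $\zeta^2\ne1$. The centralizer of $\mathrm{diag}(\zeta,\zeta^{-1})$ in $\Gamma$ is diagonal. It maps onto the diagonal torus of $\mathrm{SL}_2(R/J)$, because the kernel of reduction is pro-$p$. So $\Gamma$ contains $\mathrm{diag}(u,u^{-1})$ for every Teichmüller unit $u$.

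The squares of these units span $R_0=\prod W(k_j)$. Hence $\Gamma$ contains $\mathbf n(\beta)$ and $\bar{\mathbf n}(\beta)$ for $\beta\in R_0+R_0t$. Since $R=R_0+R_0t+J^2$, the group $\Gamma$ maps onto $\mathrm{SL}_2(R/J^2)$. Commutators now produce every layer $\mathfrak{sl}_2\otimes J^i/J^{i+1}$. ∎

**Lemma 4.2.2.** *Keep these assumptions.*

1. *Let $e\ne0$ be an idempotent of $R$, and let $\xi(x)\ne0$. There is $x'$ with $\xi(x')\ne0$ and $(1-e)x'=(1-e)x$, such that $q(ex')$ and $q(x')$ are units.*
2. *Let $u\in R^\times$. Suppose that each primitive idempotent $e$ satisfies one of the following conditions:*
   - *(i) $u$ has residue $1$ in $eR$;*
   - *(ii) $eu$ is a square, and all the $E_i$ occurring in $eU$ are split and exhaust $eU$;*
   - *(iii) $eu$ is a square, $eR$ has residue field $\mathbb F_p$, and $\det(eU)$ has even valuation;*
   - *(iv) $eR=\mathcal O_{F_i}$ for a factor with $E_i/F_i$ unramified or split.*

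   *Then for every $x$ there is $x'$ with $a(x')=u\,a(x)$ and $\xi(x')=\xi(x)$.*

*Proof.* (1) Fixing $(1-e)x$ gives a non-zero $K$-fixed vector of $\mathcal R(g|_{eU})$. Its support contains a vector of unit norm, for otherwise Lemma 4.2.1 would apply to it with $t=1/p$. The support is stable under $\mathbb Z_p^\times$, and squares of units take at least two values modulo $p$. So we can rescale this vector to make $q(x')$ a unit too.

(2) The diagonal torus gives $\xi(vx)=\kappa(v)\xi(x)$ for $v\in R^\times$, where $\kappa$ is a character with values in the eighth roots of unity. It is trivial on the pro-$p$ group $1+J$. The formulas for the Weil representation show that it is trivial on $(eR)^\times$ in case (ii), and on $\mathbb Z_p^\times\subset eR$ in case (iii). In these three cases we multiply $ex$ by a square root of $eu$.

In case (iv), $eu$ is a norm from $E_i$. The $i$-th factor of $\xi$ is the spherical vector of $I(\chi_i,0)$, whose Whittaker function depends only on $|a_i|$. ∎

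### 4.3. Pairs of polynomials

For a regular semisimple pair put
$$c=q(x),\qquad P(z)=\det(1-zg),\qquad\mathcal C(z)=\Big\langle\frac{1+zg}{1-zg}\,x,\,x\Big\rangle .$$
If $c\ne0$, put $Q(z)=\det(1-zgr_x)$. The formula for a rank one change of a determinant gives
$$\mathcal C=c\,Q/P.\tag{4.3.1}$$
So the *triple* $(c,P,Q)$ determines $(U,g,x)$ up to isometry. Condition (R) reads $D(c,P,Q)=D(c,Q,P)$ for units $c$. Each of the two polynomials satisfies $z^nP(1/z)=\pm P(z)$, and their signs are opposite.

Let $P$ be separable, and let $Q'$ be prime to $P$, with $Q'(0)=1$ and the same sign as $Q$. Then
$$a(x')=\frac{c'Q'(g)}{c\,Q(g)}\,a(x)\quad\Longrightarrow\quad(g,x')\text{ has triple }(c',P,Q').\tag{4.3.2}$$
This holds because $\mathcal C$ is determined by its residues and by $\mathcal C(0)=-\mathcal C(\infty)$. In particular, a small perturbation of $x$ makes $Q$ separable. Since $D(g,\cdot)$ is locally constant, we make such perturbations without comment.

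Now fix $D\in\mathcal D_r(U)$, and put
$$t=p^r(g+g^{-1}),\qquad R=\mathbb Z_p[t].$$
By Lemma 4.2.1, on the support of $D$ the series $P(p^rz)$ and $\mathcal C(p^rz)$ have integral coefficients. Let $\bar P$ and $\bar{\mathcal C}$ be their reductions modulo $p$, and define $\bar Q$ in the same way.

We have $\bar{\mathcal C}=\sum_e\bar{\mathcal C}_e$, where $e$ runs over the primitive idempotents of $R$ and $\mathcal C_e$ is formed with $ex$. Each root of $\bar P$ belongs to exactly one $e$, and the finite poles of $\bar{\mathcal C}_e$ are among the roots belonging to $e$. Always $\bar{\mathcal C}_e(0)\equiv q(ex)$. At infinity there are two cases.

- If $r=0$, then $\deg\bar P=n$ and $\bar{\mathcal C}_e(1/z)=-\bar{\mathcal C}_e(z)$.
- If $r>0$, then $\bar{\mathcal C}_e\equiv\sum_j\langle t^jex,x\rangle z^j$. This function vanishes at $\infty$ if $t$ is a unit in $eR$. Otherwise it is a polynomial, and no root belongs to $e$.

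**Lemma 4.3.3.** *Let $D\neq0$, and let $k$ be the largest degree of $\bar P$ on its support. Then the support contains a triple with $c$ a unit, $\deg\bar P=k$, and $\bar P,\bar Q$ coprime.*

*Proof.* Consider the triples in the support with $c$ a unit, $P$ and $Q$ separable, and $\max(\deg\bar P,\deg\bar Q)=k$. They exist by Lemma 4.2.2(1). Choose one for which the rational function $\bar Q/\bar P$ has the largest degree.

Suppose $\bar P$ and $\bar Q$ have a common root. By (R) we may assume that it is not a pole of $\bar Q/\bar P$. Let $e$ be the idempotent to which it belongs. The other roots belonging to $e$ are its conjugates, together with their inverses if $r=0$. So $\bar{\mathcal C}_e$ has no pole, and its value at infinity shows that it is zero.

Replace $x$ by the vector $x'$ of Lemma 4.2.2(1). The new $\bar{\mathcal C}_e$ takes different values at $0$ and $\infty$, so it has a finite pole. The other summands are unchanged. Thus the degree of $\bar{\mathcal C}$ increases. Neither $\bar P$ nor the order of a pole at infinity has changed, so the new triple is again of the kind considered. This is a contradiction. Finally, exchange $P$ and $Q$ if necessary. ∎

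### 4.4. The case $r=0$

**Proposition 4.4.1.** *We have $\dim\mathcal D_0(U)\le1$. If $U$ has no self-dual lattice, then $\mathcal D_0(U)=0$.*

*Proof.* Call a triple *unimodular* if $c$ is a unit and $P,Q$ are separable and integral with coprime reductions. For such a triple, the lattice $\mathbb Z_p[g]x$ is integral. The rank of its form modulo $p$ is at least $\deg\bar{\mathcal C}=n$, so it is self-dual. By Lemma 4.3.3, it now suffices to show that $D$ is constant on the unimodular triples of $U$.

By (4.3.2), Lemma 4.2.2(2)(i) and (R), the value of $D$ depends only on $(c,\bar P,\bar Q)$. We may therefore choose the lift $P$ so that $eR$ is a discrete valuation ring for each $e$ not belonging to the roots $\pm1$. To do this, lift each primary factor $\bar\pi^j$, in the variable $z+z^{-1}$, to $\pi^j+p$. Cases (iii) and (iv) of Lemma 4.2.2(2) then give the following rule:

$(*)$ We may replace $(c,Q)$ by any $(c',Q')$ forming a unimodular triple with $P$, without changing $U$ or the value of $D$, provided that $c'\bar Q'/c\bar Q$ is a square at each of $\pm1$ that is a root of $\bar P$.

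The same rule holds with $P$ and $Q$ exchanged.

Let $n$ be odd. We may assume $P(1)=Q(-1)=0$. Adjusting $c$ at each step, we use $(*)$ to reach $\bar Q=(1+z)^n$, and then $\bar P=(1-z)^n$. The square class of $c$ is then determined by $\det U$, because $n$ is odd.

Let $n$ be even. We may assume $Q(\pm1)=0$, so that $\bar P(\pm1)\ne0$. By $(*)$ we can reach $\bar Q=(1-z)(1+z)^{n-1}$ with any value of $c$. Now $P(1)P(-1)$ equals $\det U$ modulo squares. So for any other $P'$ that occurs, $\bar P'/\bar P$ has the same square class at $1$ and at $-1$. For a suitable $c'$, the rule $(*)$ takes $P$ to $P'$. ∎

### 4.5. Descent

Let $r>0$. If $t$ is integral, write $R=R_b\times R_s$, with $t$ a unit in the *big* factor $R_b$ and topologically nilpotent in the *small* factor $R_s$. We decompose $U$, $g$, $x$ and $P$ accordingly.

The eigenvalues of $g_b$ have valuation $\pm r$. So all its $E_i$ are split, and $U_b=H^k$, where $H$ is the hyperbolic plane and $k=\deg\bar P$. If $P_b$ and $P_b'$ are two such polynomials of the same degree, then
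$$P'_b(z)/P_b(z)=\pi'(t)/\pi(t),\qquad t=p^r(z+z^{-1}).$$
Here $\pi,\pi'\in\mathbb Z_p[t]$ are monic, have unit constant terms, and reduce to the reciprocals of $\bar P_b,\bar P'_b$. On a small factor this ratio is congruent to the scalar $\pi'(0)/\pi(0)$.

Call $(g_b,x_b)$ *primitive* if $\beta\mapsto\langle\beta x_b,x_b\rangle$ generates $\mathrm{Hom}(R_b,\mathbb Z_p)$. This means that $\bar{\mathcal C}_b$ is defined and has exact denominator $\bar P_b$. For fixed $g_b$, every proper fraction with this exact denominator occurs.

Let $\mathcal D_{r,k}\subset\mathcal D_r(U)$ consist of the functions supported where $\deg\bar P\le k$. Fix $D\in\mathcal D_{r,k}$, and write $U=H^k\oplus U_s$.

**Lemma 4.5.1.** *If $D(g,x)\ne0$ and $\deg\bar P=k$, then $\langle t^jx_s,x_s\rangle\in p\mathbb Z_p$ for all $j\ge1$. In particular $\mathcal D_{r,0}\subset\mathcal D_{r-1}(U)$.*

*Proof.* Suppose $\langle tx_s,x_s\rangle$ is a unit. Replacing $x_s$ by $(1+ut)x_s$ with $u\in\mathbb Z_p$ keeps us in the support. Modulo $p$, the norm $q(x)$ becomes a non-constant polynomial in $u$ of degree at most two, so we can make it a unit. The polynomial $\bar{\mathcal C}_s$ remains non-constant. Hence $\deg\bar Q>k$, contradicting (R).

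This proves the case $j=1$. For the other $j$, fix $x_b$ and apply Lemma 4.2.1 to $t/p$ on $U_s$. ∎

**Lemma 4.5.2.** *Let $k\ge1$ and fix a small pair $(g_s,x_s)$. Then $D(g_b\oplus g_s,x_b+x_s)$ has the same value for all primitive pairs $(g_b,x_b)$ in $H^k$.*

*Proof.* By Lemma 4.5.1 we may assume that $\bar{\mathcal C}_s$ is the constant $q(x_s)\bmod p$, since otherwise all the values are zero.

Suppose $c$ is a unit, and let $\bar P'_b$ be prime to $\bar Q$. Assume that either $\bar P_b'=\bar P_b$ or $\bar Q$ is separable. Put $c'=c\,\pi(0)/\pi'(0)$. Lemma 4.2.2(2), applied to $gr_x$ with conditions (i) and (iv), gives
$$D(c,P_bP_s,Q)=D(c,Q,P_bP_s)=D(c',Q,P'_bP_s)=D(c',P'_bP_s,Q).\tag{4.5.3}$$
The big part of the last triple is primitive. Its small part is obtained by multiplying $a(x_s)$ by $c'\pi(t)/c\pi'(t)$, which is a square. By condition (iii) we may restore $x_s$.

By condition (ii), multiplying $x_b$ by a unit of $R_b$ does not change the value. The squares of units span $R_b$, so in this way we can make $c$ a unit. Then (4.5.3) replaces $P_b$ by a congruent polynomial for which $R_b$ is the maximal order. For such a polynomial the value is independent of the primitive vector $x_b$, by condition (iv).

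It remains to compare two such polynomials $P_b$ and $P_b'$. If $q(x_s)\equiv0$, choose $x_b$ so that $\bar Q=1$. Otherwise choose $x_b$ so that $\bar Q$ is irreducible of degree $k$ and prime to $\bar P_b\bar P'_b$. This is possible because $p\ge5$ gives at least three such irreducible polynomials with constant term $1$. In both cases (4.5.3) applies. ∎

*Proof of Theorem 4.1.2.* For $k\ge1$, let $D'(g_s,x_s)$ be the common value in Lemma 4.5.2, and put $D'=0$ when $g_s$ is not small. We claim that $D'\in\mathcal D_{r-1}(U_s)$. Condition (M) follows from Lemma 4.2.1, and condition (B) from Lemma 4.5.1.

For (R), let $(c,P_s,Q_s)$ be a triple of $U_s$ with $c$ a unit. By Lemma 4.5.1, both values to be compared vanish unless $P_s$ and $Q_s$ are both small. Choose $P_b,P_b'$ with coprime reductions, and put $c'=c\,\pi(0)/\pi'(0)$. Consider the triples
$$(c',P_bP_s,P'_bQ_s)\qquad\text{and}\qquad(c',P'_bQ_s,P_bP_s).$$
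Both belong to $U$ and have primitive big parts. Their small parts are $(c,P_s,Q_s)$ and $(c,Q_s,P_s)$, up to multiplying $a(x_s)$ by the square of a unit. So (R) for $D$ implies (R) for $D'$.

If $D'=0$, then $D\in\mathcal D_{r,k-1}$ by Lemma 4.3.3. Therefore
$$\dim\mathcal D_r(U)\le\sum_{k=0}^{\rho}\dim\mathcal D_{r-1}(U\ominus H^k).$$
If $U\ominus H^k$ has a self-dual lattice, then so does $U$. Induction on $r$, starting from Proposition 4.4.1, gives the two required bounds. ∎

## 5. Orbital integrals and the fundamental lemmas

### 5.1. The orbital integrals

Let $G_k=\mathrm{GL}_k(\mathbb Q_p)$, embedded in the upper left corner of $G_{k+1}$. Let $K_k=\mathrm{GL}_k(\mathbb Z_p)$, and let $N_k$ be the upper unipotent subgroup. Let $\tilde G_k$ be the block compatible metaplectic double cover [KP, KM]. We identify $K_k$, $G_1$ and all unipotent subgroups with their standard lifts.

Elements of complementary diagonal blocks commute up to the Hilbert symbol of their determinants. If $X$ has separable characteristic polynomial and $u\in\mathbb Q_p[X]^\times$, their commutator is [KP, Proposition 0.1.5]
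$$(\det u,\det X)\cdot(u,X)_{\mathbb Q_p[X]}.\tag{5.1.1}$$

Let $\Phi$ be the genuine $K_k$-bi-invariant function on $\tilde G_k$ that is supported on the integral matrices with square elementary divisors and satisfies
$$\Phi\big(\mathrm{diag}(p^{2\lambda_1},\dots,p^{2\lambda_k})\big)=p^{\sum(i-1)\lambda_i}\qquad(\lambda_1\ge\dots\ge\lambda_k\ge0)$$
on the standard lifts.

Call $X$ *Hessenberg* if $X_{i+1,i}=1$ and $X_{ij}=0$ for $i>j+1$. An invertible Hessenberg matrix can be written as $u\,z\,\sigma_k\,u'$, where $u,u'\in N_k$, $z\in G_1$, and $\sigma_k\in K_k$ is the cyclic permutation $e_i\mapsto e_{i+1}$. The same product defines a lift $\tilde X$. This choice plays the role of a transfer factor.

Put $d_k(z)=\sigma_k^{-1}z\sigma_k\in\tilde G_k$ and $w=(0,\dots,0,1)$. Write $\mathbf n(v)$ and $\bar{\mathbf n}(w)$ for the unipotent matrices in $G_{k+1}$ with last column $v$ and last row $w$. The lift $X\mapsto\tilde X$ is compatible with multiplication by $N_k$ on both sides and by $d_k(z)$ on the right. Moreover $\tilde X\,\bar{\mathbf n}(w)$ is the lift of $X\bar{\mathbf n}(w)$, because $\sigma_k\bar{\mathbf n}(w)$ is a Hessenberg matrix in $K_{k+1}$. So the lift of $\left(\begin{smallmatrix}X&v\\w&c\end{smallmatrix}\right)$ equals each of
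$$\bar{\mathbf n}(wX^{-1})\,\tilde X\,d_{k+1}(c-wX^{-1}v)\,\mathbf n(X^{-1}v),\qquad\mathbf n(v/c)\,\widetilde{(X-vw/c)}\,\bar{\mathbf n}(w)\,d_{k+1}(c)\tag{5.1.2}$$
whenever that expression is defined.

Let $(g,x)$ be regular semisimple in $V$ or $\mathbb V$. Put $c=q(x)$ and
$$\mathbf a=\tfrac14(2+g+g^{-1}),\qquad\mu(\zeta)=\langle(\mathbf a-\zeta)^{-1}x,x\rangle .$$
For $\zeta=\frac14(2+z+z^{-1})$ we have $\mathcal C(z)=\frac14(z-z^{-1})\mu(\zeta)$. By (4.3.1), the function $\mu'$ attached to $(gr_x,x)$ satisfies
$$\zeta(\zeta-1)\,\mu\,\mu'=c^2.\tag{5.1.3}$$

Choose Hessenberg matrices $A\in G_m$ and $B\in G_{n-m}$, and a column $v$, as follows.

**(I)** *Odd $n$.* Replace $g$ by $-g$ if necessary, so that $\det g=1$. Require
$$(1-\zeta)\mu=c-w(A-\zeta)^{-1}v,\qquad B=\begin{pmatrix}A-1&v\\w&c\end{pmatrix}.$$

**(II)** *Even $n$ and $\det g=1$.* Require $\mu=w(A-\zeta)^{-1}v$ and $B=A-1$.

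**(III)** *Even $n$ and $\det g=-1$.* Require
$$\zeta(\zeta-1)\mu=c_1-c\zeta-w(A_0-\zeta)^{-1}v,\quad A=\begin{pmatrix}A_0&v\\w&c_1\end{pmatrix},\quad B=\begin{pmatrix}A_0-1&v\\w&c_1-c\end{pmatrix}.$$

One can take $A$, or $A_0$ in case (III), to be the companion matrix of the denominator of the left side. The data are unique up to upper unipotent conjugation. The matrices $A$ and $B$ are invertible because $\mathcal C$ has exact denominator $P$ and has odd order at $z=\pm1$.

Put $\delta=(-1)^m\det V$ and $\eta(h)=(\det h,\delta)$. Since $(g-g^{-1})^2=16\,\mathbf a(\mathbf a-1)$, the determinant formula for trace forms shows that $\det A\det B$ equals $\delta$ modulo squares.

For $f'\in\mathcal H'$, write the cosets in $G_{2m}/K_{2m}$ as $\gamma=\left(\begin{smallmatrix}1&Y\\0&1\end{smallmatrix}\right)\left(\begin{smallmatrix}h_2&0\\0&h_1\end{smallmatrix}\right)$, and define
$$\Psi_{f'}(\tilde A,\tilde B)=\sum_\gamma f'(\gamma)\,\psi\big(\mathrm{tr}(A-B)Y\big)\,\eta(h_2)\,\Big|\frac{\det h_2}{\det h_1}\Big|^{\frac{n-1}2}\Phi(h_1^{-1}\tilde Ah_2)\,\Phi(h_1^{-1}\tilde Bh_2).$$
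For odd $n$, only the upper left $m\times m$ block of $B$ enters $A-B$. We use the same lifts of $h_1,h_2$ in both factors, so their choice does not matter.

**Definition 5.1.4.** Put $k=m$ in cases (I) and (II), and $k=m-1$ in case (III). Then
$$\mathrm{Orb}(g,x,f',s)=\sum_{h\in G_k/K_k}\Psi_{f'}(h^{-1}\tilde Ah,h^{-1}\tilde Bh)\,\eta(h)\,|\det h|^s,$$
where in case (II) we sum only over those $h$ for which $h^{-1}v$ and $wh$ are integral.

The function $\Psi_{f'}$ has bounded support, and $v,w$ are cyclic. So the sum is finite, and it is locally constant in $(g,x)$.

### 5.2. Exceptional representations

Let $\Theta_{2k}$ be the unramified exceptional representation of $\tilde G_{2k}$. It has a unique Shalika functional $\ell$ up to scalars [Kap, Theorem 3.1]. This functional transforms by $\psi(\mathrm{tr}\,Y)$ under $\left(\begin{smallmatrix}1&Y\\0&1\end{smallmatrix}\right)$, and by a unitary genuine character under the diagonal $G_k$. For $\theta\in\Theta_{2k}$ and $X\in\tilde G_k$ put
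$$\Phi_\theta(X)=|\det X|^{-(2k-1)/4}\,\ell(X\theta).$$
For the normalized spherical vector we have $\Phi_{\theta_0}=\Phi$ [KM, Lemma 4.2].

The Jacquet modules of $\Theta_{2k}$ are exceptional representations of Levi subgroups [KP; Kab, Theorem 5.1]. The restriction of $\Theta_2$ to $\widetilde{\mathrm{SL}}_2$ is a sum of even Weil representations.

The element $\left(\begin{smallmatrix}1&Y\\0&1\end{smallmatrix}\right)$ multiplies $\Phi_\theta(X)$ by $\psi(\mathrm{tr}\,XY)$. Up to a constant of absolute value one, $\mathrm{diag}(h_2,h_1)$ sends it to
$$(\det h_1,\det X)\,|\det h_2/\det h_1|^{(2k-1)/4}\,\Phi_\theta(h_1^{-1}Xh_2).$$
Thus for even $n$, on the locus where $\det A\det B$ has square class $\delta$, the function $\Psi_{f'}$ is the one attached to the $K_{2m}$-fixed vector
$$f'\cdot(\theta_0\otimes\bar\theta_0)\in\Theta_{2m}\otimes\bar\Theta_{2m}\otimes\eta .$$

The next lemma is essentially due to Mao–Wan [MW]. We include a proof in our normalization. In it, $w$ is an arbitrary row.

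**Lemma 5.2.1.** *Fix $X\in\tilde G_k$ and $d\in\mathbb Q_p^\times$. For $\theta\in\Theta_{2k+2}$, the function*
$$\phi_\theta(v,w,y)=\Phi_\theta\big(\bar{\mathbf n}(wX^{-1})\,X\,d_{k+1}(dy^2)\,\mathbf n(X^{-1}v)\big)$$
*extends to a Schwartz function. The map $\theta\mapsto\phi_\theta$ intertwines the $\widetilde{\mathrm{SL}}_2$ of the plane $\Pi=\langle e_{k+1},e_{2k+2}\rangle$ with the Weil representation of the form $wX^{-1}v+dy^2$.*

*Proof.* Translating $\theta$ by $Xd_{k+1}(d)$ reduces us to $X=1$ and $d=1$. Let $W_1=\langle e_1,\dots,e_k\rangle$ and $W_2=\langle e_{k+2},\dots,e_{2k+1}\rangle$. The unipotent radical of the stabilizer of $W_1\subset W_1\oplus\Pi$ has center $\mathrm{Hom}(W_2,W_1)$. It acts through a Heisenberg group on the coinvariants of $\Theta_{2k+2}$ for the character $\psi\circ\mathrm{tr}$ of this center. By the Stone–von Neumann theorem, these coinvariants are $\mathcal S\otimes\pi$, where $\mathcal S$ is the Weil representation of $wv$. The functional $\ell$ is evaluation at $0$ tensored with the unique $\psi$-Whittaker functional of $\pi$.

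We recover $\pi$ by taking further coinvariants under the Lagrangian $\mathrm{Hom}(\Pi,W_1)$. So $\pi$ maps onto the Shalika quotient of the Jacquet module along $\mathrm{Hom}(\Pi,W_1\oplus W_2)$. That quotient is a sum of even Weil representations. It is $\psi$-generic, because the Levi subgroup permutes the pairs of non-degenerate characters transitively.

By uniqueness, there is an equivariant map $\theta\mapsto\phi'_\theta$ to the Schwartz space with $\ell(\theta)=\phi'_\theta(0,0,1)$. Translating by the Heisenberg group and by the torus of $\mathrm{SL}_2$ gives $\phi'_\theta=\kappa(y)\phi_\theta$ for a character $\kappa$. For $\theta_0$, both functions equal $1$ at $(0,0,y)$ for all non-zero $y\in\mathbb Z_p$. So $\kappa=1$. ∎

### 5.3. The two symmetries

**Proposition 5.3.1.** *Let $f'\in\mathcal H'$.*

1. *For separable $g$, there is a $K$-fixed section of $\mathcal I(g,s)$, holomorphic at $0$, whose Whittaker function is $\mathrm{Orb}(g',\cdot,f',s)$ on every form $g'$ of $g$.*
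2. *If $q(x)$ is a unit, then $\mathrm{Orb}(gr_x,x,f',s)=\mathrm{Orb}(g,x,f',s)$.*
3. *The number $\langle gx,x\rangle$ is bounded on the support of $\mathrm{Orb}$.*

*Proof.* (1) Put $A_0=A$ in cases (I) and (II), and put $B_0=A_0-1$ in all cases. Then $\mathbb Q_p[A_0]=F'$, and $A_0$ stays fixed as $x$ varies. The partial fraction expansion of $\mu$ shows that
$$\mathrm{tr}(\beta a(x))=w\,\beta\,b\,v\qquad(\beta\in F'),$$
where $b=B_0^{-1}$, $1$, $-(A_0B_0)^{-1}$ in the three cases. It also identifies the Schur complements. In case (I), that of $B$ is $q(x^0)$. In case (III), those of $A$ and $B$ are $q(x^-)$ and $-q(x^+)$, where $x^\pm$ are the components of $x$ in $\ker(g\mp1)$.

Using the first expression in (5.1.2), regard the summand for a fixed $h$ as a function $\phi_h(v,w,x^0)$, with $w$ now variable. We claim that $\phi_h$ is a $K$-fixed Schwartz function for the form $wbv+q(x^0)$.

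In case (II), it is a multiple of the characteristic function of a self-dual lattice. In case (I), the claim follows from Lemma 5.2.1, because $h,h_1,h_2$ act through elements commuting with $\widetilde{\mathrm{SL}}_2$.

In case (III), apply Lemma 5.2.1 to both factors of $\Theta_{2m}\otimes\bar\Theta_{2m}$, giving $A$ and $B$ independent borders
$$(v+A_0v_0,\ w+w_0A_0)\qquad\text{and}\qquad(v+B_0v_0,\ w+w_0B_0).$$
We obtain a $K$-fixed Schwartz function for the form $wbv+q(x^0)+w_0v_0$. By $K_{2m}$-invariance, it is supported on the self-dual lattice where $h^{-1}v_0$ and $w_0h$ are integral, and it is invariant under translation by that lattice. So it is the product of $\phi_h$ with the characteristic function of this lattice. The claim follows.

By (5.1.1), replacing $h$ by $uh$ with $u\in F'^\times$ changes $(v,w)$ to $(u^{-1}v,wu)$ and multiplies the summand by
$$(u,A_0B_0)_{F'}\,(\det u,\det A\det B)\,\eta(u)\,|u|^s=\chi(u)|u|^s .$$
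Only finitely many double cosets $F'^\times hK_k$ contribute, since $h^{-1}A_0h$ is bounded. So $\mathrm{Orb}$ is a finite combination of integrals (2.4.1) of $K$-fixed functions, with entire coefficients.

(2) Let $n$ be odd, and put $B'=A-1-vw/c$. The second expression in (5.1.2) gives
$$\Phi(h_1^{-1}\tilde Bh_2)=(c,\det h_2)\cdot1\big(h_1^{-1}v,\ wh_2\text{ integral}\big)\cdot\Phi(h_1^{-1}\tilde B'h_2).$$
The additive character in $\Psi_{f'}$ is just $\psi(\mathrm{tr}\,Y)$. So $\mathrm{Orb}$ is given by an expression in $(\tilde A,\tilde B',v)$ that is symmetric in its first two arguments.

We have $(1-\zeta)\mu=c\det(B'+1-\zeta)/\det(A-\zeta)$. By (5.1.3), the data attached to $(-gr_x,x)$ are therefore
$$(-\epsilon B'\epsilon,\ -\epsilon A\epsilon,\ \epsilon v),\qquad\epsilon=\mathrm{diag}(\dots,1,-1,1).$$
The lift of $-\epsilon X\epsilon$ differs from $(-\epsilon)\tilde X\epsilon$ by a sign that depends only on the parity of $\mathrm{val}\det X$. This parity is the same for $A$ and $B'$, since $\det A\det B'$ has square class $c\delta$. Substituting $\epsilon h$ for $h$ proves the equality.

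Let $n$ be even. We may assume that $g$ is in case (III). Put $A_1=A\,\mathrm{diag}(1,\dots,1,c)^{-1}$. By (5.1.3), the data of case (II) for $gr_x$ are $A_1$ and $v=ce_m$. Their integrality conditions force $h\in G_{m-1}K_m$. The two sums then agree term by term, since $\Psi_{f'}$ is invariant under simultaneous right multiplication by $d_m(c)\in K_m$.

(3) Expanding $\mu$ at infinity shows that $q(x)$ and $\langle\mathbf ax,x\rangle$ are $G_k$-invariant polynomials in the data. They are bounded because the summand has bounded support. ∎

### 5.4. The fundamental lemma

**Theorem 5.4.1.** *The function $\mathrm{Orb}(g,x,f',0)$ vanishes on $\mathbb V$ and equals $\mathrm{Lat}(g,x,\mathrm{res}f')$ on $V$.*

*Proof.* By local constancy we may take $g$ separable. Proposition 5.3.1 and Theorem 4.1.2 give the vanishing on $\mathbb V$. They also show that on $V$ the function equals $\mathrm{Lat}(\cdot,\cdot,f)$ for some $f\in\mathcal H$. We identify $f$ by computing the limit (4.1.3).

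Take $g$ as in (4.1.3), and put $\alpha_i=(1+z_i)^2/4z_i$ and $\beta_i=\alpha_i-1$. Then $\alpha_i/\beta_i$ is a square for $i\le\rho$. If $\rho=m-1$, choose the anisotropic coordinate $z_m$ so that $\alpha_m$ and $\beta_m$ are units; their ratio has square class $\delta$. We have
$$|\mathrm{disc}(g)|^{1/2}=\prod_{i<j}|\alpha_i-\alpha_j|\cdot\prod_i|\beta_i|^{(n-2m)/2}.$$

**Step 1: passage to the limit.** Choose $A$ lower bidiagonal with diagonal $(\alpha_i)$. By (5.1.2), a lower unipotent conjugation takes $\tilde A$ and $\widetilde{A-1}$ to
$$\tilde\alpha=d_1(\alpha_1)\cdots d_m(\alpha_m)\qquad\text{and}\qquad\tilde\beta=d_1(\beta_1)\cdots d_m(\beta_m).$$
It leaves the last coordinate of $w$ equal to $1$. The Iwasawa decomposition writes $\mathrm{Orb}$ as an integral (2.4.1) over the diagonal torus, for the function $\phi=\int_{N_m}\phi_u\,du$.

We claim that the limit is $\phi(0)$. Each split coordinate contributes $2j+O(1)$, which proves the claim when $\rho=m$. Otherwise the last coordinate contributes a sum of two Tate integrals. They cancel on $\mathbb V$, by the vanishing already proved, and hence they are equal on $V$. Since $N_m$ fixes the row $e_m^*$, one of them is
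$$\phi(0)\int_{\mathbb Z_p}\eta(u)|u|^s\,d^\times u\,\Big|_{s=0}=\tfrac12\phi(0).$$
This proves the claim.

For odd $n$ and small $y$, the formula defining $\Phi$ gives
$$\Phi(h_1^{-1}X\,d_{m+1}(\delta y^2)\,h_2)=\eta(h_2)\,|\det h_1^{-1}Xh_2|^{-1/2}\,\Phi(h_1^{-1}Xh_2).$$
So $\phi(0)$ is $\prod|\beta_i|^{-1/2}$ times its value for the split space of dimension $2m$. We may therefore assume that $n$ is even.

Let $\mathfrak n$ be the Lie algebra of $N_m$, and lift $\alpha+\mathfrak n$ to $\tilde\alpha N_m$, and likewise for $\beta$. Then
$$\prod_{i<j}|\alpha_i-\alpha_j|\cdot\phi(0)=\int_{\mathfrak n}\Psi_{f'}(\alpha+Y,\beta+Y)\,dY=\int_{\mathfrak n\times\mathfrak n}\Psi_{f'}(\alpha+Y,\beta+Y')\,dY\,dY'.\tag{5.4.2}$$
The second equality holds because $\Psi_{f'}(A,B)$ vanishes unless $A-B$ is integral, and is invariant under simultaneous left multiplication by $N_m(\mathbb Z_p)$.

**Step 2: descent to $\mathrm{GL}_2^m$.** Let $\mathsf Q\subset G_{2m}$ be the parabolic subgroup with successive blocks $\langle e_i,e_{m+i}\rangle$. The Jacquet module of $\Theta_{2m}$ along $\mathsf Q$ has a non-zero $\psi$-Whittaker functional.

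View $\Theta_{2m}$ as the sections of a sheaf on the characters $X$ of the Shalika unipotent group. This functional is supported on $X\in N_m$, where the stalks are lines, and it is $N_m$-invariant. So it is a multiple of $\int_{N_m}\Phi_\theta$. It follows that $\theta\mapsto\int_{\mathfrak n}\Phi_\theta(\alpha+Y)\,dY$ is invariant under the unipotent radical of $\mathsf Q$, and the same holds for $\beta$.

Hence (5.4.2) equals $\int f'(\gamma)\mathcal W(\gamma)\,d\gamma$, for a right $K_{2m}$-invariant function $\mathcal W$ that is left invariant under this radical and is of Whittaker type in each block. Lemma 5.2.1 gives
$$\int\Phi\big(X\,d_{k+1}(d)\,\mathbf n(X^{-1}v)\big)\,dv=\Phi(X)\,\Phi(d).$$
Indeed, integrating over $v$ at $w=0$ is an equivariant map to the Weil representation of $dy^2$. The result is fixed by $K$, so it is a multiple of $\Phi(dy^2)$, and the multiple is read off when $dy^2$ is a unit. By induction, $\int_{\mathfrak n}\Phi(\alpha+Y)\,dY=\prod\Phi(\alpha_i)$ for every diagonal $\alpha$.

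A change of variables now gives, for $\gamma=\mathrm{diag}(u_1,\dots,u_m,u_1',\dots,u_m')$,
$$\mathcal W(\gamma)=\eta(u_m)\prod_{i=1}^m|u_iu_i'|^{m+1-2i}\cdot\prod_{i=1}^m\Big|\frac{u_i}{u_i'}\Big|^{1/2}\Phi\Big(\frac{\alpha_iu_i}{u'_i}\Big)\Phi\Big(\frac{\beta_iu_i}{u'_i}\Big).$$
The Hilbert symbols from $\tilde\alpha$ and $\tilde\beta$ cancel except for $\prod_{i<m}\eta(u_i)$, which combines with $\eta(h_2)$ to give $\eta(u_m)$. The first product is the square root of the modulus character of $\mathsf Q$. So the integral is computed from the constant term of $f'$, one block at a time.

On $\mathrm{GL}_2$, the Hecke operator with Satake transform $\mathrm{tr}\,\mathrm{Sym}^j$ pairs with a spherical function of Whittaker type to give $p^{j/2}$ times its value at $\mathrm{diag}(p^j,1)$. For $i\le\rho$ this is $\Phi(\alpha_ip^j)\Phi(\beta_ip^j)$. It equals $1$ if $j\in|\mathrm{val}\,z_i|+2\mathbb Z_{\ge0}$, and $0$ otherwise. That is the multiplicity of the weight $\mathrm{val}\,z_i$ in $\mathrm{Sym}^j$. For a non-split block, the function is the spherical Whittaker function with Satake parameter $(1,-1)$.

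So (5.4.2) is the coefficient with exponent $\mathrm{val}(z)$ in the Satake transform of $\mathrm{res}f'$. Comparison with (4.1.3) gives $f=\mathrm{res}f'$. ∎

### 5.5. The arithmetic fundamental lemma

**Theorem 5.5.1.** *Let $f'\in\mathcal H'$ and $f=\mathrm{res}f'$. For every regular semisimple pair in $\mathbb V$,*
$$\mathrm{Int}(g,x,f)\log p=2\,\mathrm{Orb}'(g,x,f',0).$$

*Proof.* Let $D(g,x)$ be the difference of the two sides. By local constancy we may take $g$ separable. Lemma 3.1.1 and Proposition 5.3.1 show that $D$ satisfies (R), and (B) for some $r$.

Let $\xi(s)$ be the section in Proposition 5.3.1(1). Its difference from the flat extension of $\xi(0)$ is $s$ times a $K$-fixed holomorphic section. Hence $\mathrm{Orb}'(g,\cdot,f',0)\equiv\partial(\xi(0))$ modulo $\mathcal R(g)^K$.

By Theorem 5.4.1, the component of $\xi(0)$ in $\mathcal R(g)$ is zero, and its component in $\mathcal R(g^{(i)})$ is $\mathrm{Lat}(g^{(i)},\cdot,f)$. The other components do not contribute to the derivative. Thus
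$$\mathrm{Orb}'(g,\cdot,f',0)\equiv\sum_{E_i\text{ a field}}\partial\,\mathrm{Lat}(g^{(i)},\cdot,f)\pmod{\mathcal R(g)^K}.$$
By Proposition 3.3.1, the function $D$ satisfies (M). So $D\in\mathcal D_r(\mathbb V)$, which is zero by Theorem 4.1.2. ∎

Finally, let $n\ge4$ and $q(x)=1$. For $f^\flat$ in the Hecke algebra in dimension $n-1$, let $T_{f^\flat}\Delta$ be the corresponding combination of Hecke correspondences in $\mathcal N^\flat\times\mathcal N^\flat\subset\mathcal N^\flat\times\mathcal N$.

**Corollary 5.5.2.** *Let $(g,x)$ be regular semisimple. The number $\langle T_{f^\flat}\Delta,g\Delta\rangle$ vanishes unless $\langle gx,x\rangle\in\mathbb Z_p$. In that case, replace $g$ by $r_xg$ if necessary so that $y=gx-x$ has unit norm. Put $g^\flat=r_yg\in\mathrm O(x^\perp)$, and let $u$ be the projection of $g^{-1}x$ to $x^\perp$. Then*
$$\langle T_{f^\flat}\Delta,g\Delta\rangle\log p=2\,\mathrm{Orb}'(g^\flat,u,f',0)$$
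*for every $f'$ with $\mathrm{res}f'=f^\flat$.*

*Proof.* The vanishing follows from (G1). Replacing $g$ by $r_xg$ does not change the number, since $r_x$ acts trivially on $\mathcal N^\flat$. The pair $(g^\flat,u)$ is regular semisimple, because a $g^\flat$-stable subspace of $x^\perp$ orthogonal to $u$ is $g$-stable.

The cycle $g\Delta$ meets $\mathcal N^\flat\times\mathcal N^\flat$ properly, in the graph of $g$ over the divisor $\mathcal Z(u)\subset\mathcal N^\flat$. On this divisor, $g$ takes values in $\mathcal Z(x)\cap\mathcal Z(gx)\subset\mathcal Z(y)$, so it agrees with $g^\flat$. The number is therefore $\mathrm{Int}(g^\flat,u,f^\flat)$, and Theorem 5.5.1 applies in dimension $n-1$. ∎
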